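# The sharp interface limit of the stochastic Cahn–Hilliard equation at the critical noise strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp interface limit of the Cahn–Hilliard equation with additive noise $\varepsilon^\sigma dW$, white in time and smooth in space, for every $\sigma\ge0$ and every dimension $d\ge2$. For $\sigma>0$ the limit is the deterministic Mullins–Sekerka flow. For $\sigma=0$ it is a stochastic Mullins–Sekerka flow, which we construct. In Stratonovich form, this flow has an explicit noise-induced correction to the Gibbs–Thomson law. The interfaces converge in every $C^k$ norm, with a rate, up to the first singularity of the limit.

## 1. Introduction

On a flat torus $\mathbb T$ of dimension $d\ge2$, consider
$$du=\Delta\mu\,dt+\varepsilon^\sigma dW,\qquad \mu=-\varepsilon\Delta u+\varepsilon^{-1}f(u),\qquad f(u)=u^3-u. \tag{1.1}$$
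Here $W=\sum_i g_i\beta_i$, the $\beta_i$ are independent Brownian motions, and $\sum_i\|g_i\|_{C^j}<\infty$ for every $j$. We ask how the interface between the phases $u\approx\pm1$ moves as $\varepsilon\to0$.

### 1.1 Previous results

Without noise, Alikakos, Bates and Chen [ABC] proved convergence to the Mullins–Sekerka (Hele-Shaw) flow while that flow is smooth. With noise, the following is known, under Neumann boundary conditions.

- Schindler and Blömker [SB] describe the random motion of one planar droplet over polynomially long times. In the scaling (1.1) they need $\sigma>4$.
- Antonopoulou, Blömker and Karali [ABK] prove convergence to the deterministic flow for $\sigma>23/3$ if $d=2$, and for $\sigma>11$ if $d=3$. They conjecture a stochastic limit at $\sigma=1$, with $W$ added to the Gibbs–Thomson law. Rougher noise with large $\sigma$ is treated in [BYZ, BM].
- Yang and Zhu [YZ] obtain subsequential convergence to deterministic varifold solutions for $\sigma>1/2$, and treat $\sigma=1/2$ under radial symmetry. They reach $\sigma=0$ only for time-smoothed noise, and identify that limit only under radial symmetry. They conjecture a stochastic Hele-Shaw limit in general, and note that no existence result is known for it.
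- Computations [ABNP, CSSX] suggest a stochastic limit at $\sigma=0$.

For the Allen–Cahn equation, which has a comparison principle, Xu and Zhou [XZ] recently obtained a stochastic limit with space-dependent, time-smoothed noise. To my knowledge, no stochastic free boundary limit of (1.1) has been proved.

### 1.2 The limit problem

An *interface* is a nonempty smooth closed hypersurface $\Gamma$, possibly disconnected, together with a decomposition $\mathbb T\setminus\Gamma=\Omega^+\sqcup\Omega^-$ such that $\partial\Omega^\pm=\Gamma$. Interfaces carry the $C^\infty$ topology. Let $\chi=\pm1$ on $\Omega^\pm$, let $n$ be the unit normal pointing into $\Omega^+$, and let $\kappa=-\operatorname{div}n$. Put
$$\theta(z)=\tanh(z/\sqrt2),\qquad \gamma=\tfrac12\int\theta'^2=\sqrt2/3.$$

Let $\mathcal H\phi$ be the harmonic extension of $\phi|_\Gamma$ to both phases, with restrictions $\mathcal H^\pm\phi$. Set
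$$\Lambda^\pm\phi=\mp\partial_n\mathcal H^\pm\phi,\qquad \Lambda=\Lambda^++\Lambda^-,\qquad \psi^\pm=\partial_n\phi\pm\Lambda^\pm\phi.$$
If $\Gamma$ moves with velocity $Vn$ and $\phi\in C^\infty(\mathbb T)$ is fixed, differentiating the boundary condition gives Hadamard's formula
$$\partial_t\mathcal H^\pm\phi=\mathcal H^\pm(V\psi^\pm). \tag{1.2}$$

With $\Delta_D$ the Dirichlet Laplacian of $\Omega^\pm$, define for $\lambda\ge0$
$$B^\pm_\lambda g=\pm\partial_n(-\Delta_D)^{-1}e^{\lambda\Delta_D}g,\qquad B^\pm=B_0^\pm,\qquad B=B^++B^-.$$
Thus $B^\pm$ is the adjoint of $\mathcal H^\pm$. A prime on these operators denotes $\partial_\lambda$. Heat semigroup bounds and the inequality $\|\nabla w\|_{L^2(\Gamma)}^2\lesssim\|w\|_{H^1}\|w\|_{H^2}$ give
$$\begin{gathered}
\|B^\pm_\lambda g\|_{H^{1/2}}\lesssim e^{-c\lambda}\|g\|_{L^2},\qquad
\|B^\pm_\lambda g\|_{L^2}\lesssim e^{-c\lambda}\lambda^{-1/4}\|g\|_{H^{-1}(\Omega^\pm)},\\
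\|B^{\pm\prime}_\lambda g\|_{L^2}\lesssim e^{-c\lambda}\min\big(\lambda^{-3/4}\|g\|_{L^2},\ \lambda^{-1/4}\|g\|_{H^1_0(\Omega^\pm)}\big).
\end{gathered} \tag{1.3}$$
We can therefore define a function on $\Gamma$ by
$$\mathfrak a=\frac12\sum_i\int_0^\infty\big(B^+_\lambda g_i\;B^{-\prime}_\lambda g_i-B^-_\lambda g_i\;B^{+\prime}_\lambda g_i\big)\,d\lambda .$$
It is the total signed area swept out by the planar curves $\lambda\mapsto(B^+_\lambda g_i,B^-_\lambda g_i)$.

A *solution* is a continuous adapted process of interfaces $\Gamma_t$ such that, for all $\phi\in C^\infty(\mathbb T)$, in the Itô sense,
$$d\langle\chi,\phi\rangle=-\int_\Gamma\Big[\big(\gamma\kappa-\tfrac12\mathfrak a\big)\Lambda\phi+\tfrac14\sum_{i,\pm}\psi^\pm\,B^\pm g_i\,Bg_i\Big]dt+\langle\mathcal H\phi,dW\rangle . \tag{1.4}$$
By (1.2), the sum is exactly the Itô–Stratonovich correction. So (1.4) is the Stratonovich formulation, tested against $\mathcal H\phi$, of
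$$d\chi=\Delta\mu\,dt+dW,\qquad \mu=\gamma\kappa-\tfrac12\mathfrak a\quad\text{on }\Gamma .$$
For $W=0$ this is the Mullins–Sekerka flow. Without $\mathfrak a$, it is the problem proposed in [YZ].

### 1.3 Results

**Theorem 1.** *For every interface $\Gamma_0$, equation (1.4) has a unique maximal solution $(\Gamma_t)_{t<\tau^*}$, and $\tau^*>0$ almost surely. On $\{\tau^*<\infty\}$, the solution is almost surely not contained in a compact set of interfaces.*

Let $r$ be smooth, equal to the signed distance near $\Gamma_0$, positive on $\Omega_0^+$ and negative on $\Omega_0^-$. We take $u(0)=\theta(r/\varepsilon)+v_0$, where
$$v_0|_{\Gamma_0}=0,\qquad\|v_0\|_{C^j}\lesssim\varepsilon^{-j},\qquad \|T_1\cdots T_jv_0\|_{H^1}\lesssim\varepsilon^{1/2}$$
for every $j\ge0$ and all fixed smooth vector fields $T_i$ tangent to $\Gamma_0$. For example, $v_0=0$ is allowed.

**Theorem 2.** *If $\sigma=0$, let $\Gamma_t$ solve (1.4) and put $\nu=1/2$. If $\sigma>0$, let $\Gamma_t$ be the deterministic Mullins–Sekerka flow and put $\nu=\min(\sigma,1/2)$.*

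*Let $\tau<\tau^*$ be a bounded stopping time, $k\in\mathbb N$ and $\eta>0$. With probability tending to one as $\varepsilon\to0$, the solution of (1.1) exists on $[0,\tau]$, and for all $t\le\tau$:*

1. *the set $\{u(t)=0\}$ is the normal graph over $\Gamma_t$ of a function with $C^k$ norm at most $\varepsilon^{\nu-\eta}$;*
2. *if $d_t^\varepsilon$ is the signed distance to this set, then $\|u(t)-\theta(d^\varepsilon_t/\varepsilon)\|_\infty\le\varepsilon^{1/2-\eta}$.*

By reflection, the theorem also covers boxes with Neumann conditions when the data have smooth even extensions.

The critical exponent is thus $\sigma=0$, and the conjecture of [ABK] fails for these data. Indeed, at $\sigma=1$ a sphere stays at rest in the limit, but it solves the conjectured problem only if $W$ is spatially constant on it.

We do not treat spatially rough noise, curved containers, or times beyond a singularity. In those respects the earlier results are not superseded.

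**The term $\mathfrak a$ cannot be omitted.** On $\mathbb R^d/\mathbb Z^d$, take $\Omega^+=\{0<x_1<\frac12\}$ and a single mean-zero function $g$, equal to $\sin4\pi x_1$ on $\Omega^+$ and to $\sin2\pi x_1-3\sin6\pi x_1$ on $\Omega^-$. At $x_1=0$ (upper sign) and $x_1=\frac12$ (lower sign),
$$B^+_\lambda g=\pm\frac{e^{-16\pi^2\lambda}}{4\pi},\qquad B^-_\lambda g=\frac{e^{-36\pi^2\lambda}-e^{-4\pi^2\lambda}}{2\pi},\qquad \mathfrak a=\mp\frac4{65\pi^2}.$$
So $\mathfrak a$ is not constant, and $\Lambda\mathfrak a\ne0$. By (1.3), this persists for smooth mean-zero $L^2$-approximations of $g$.

### 1.4 Method

At $\sigma=0$ the interface oscillates with speed of order $\varepsilon^{-1/2}$ on the time scale $\varepsilon$. This prevents a direct use of the spectral estimate [C] behind [ABC, ABK].

Instead, we straighten the actual zero set and estimate tangential derivatives in norms that are exactly $\frac12$-Hölder in time. In these norms the oscillations have size one, and Young's integral loses only a logarithm (Sections 4–6). Harmonic test functions and a quadratic corrector then identify the limit (Section 7).

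The corrector is in the spirit of [K, F]. Area anomalies like $\mathfrak a$ are known for other fast–slow systems [FGL, DH]. We also use the regularizing change of variables of [L] and the parameter trick of [A].

## 2. Conormal spaces

Let $\Sigma$ be an interface with signed distance $d_\Sigma$ and a tubular neighbourhood $\{|d_\Sigma|<10r_0\}$. Put $r=\varpi(d_\Sigma)$, where $\varpi$ is smooth, odd, concave on $[0,\infty)$, the identity on $[0,4r_0]$, and constant on $[5r_0,\infty)$. Near $\Sigma$ we use normal coordinates $(r,y)$, with $y\in\Sigma$.

Fix finitely many smooth vector fields $T$ that

- are tangential and independent of $r$ on $|r|\le r_0$;
- span the $y$-directions on $|r|\le3r_0$;
- span all directions on $|r|\ge2r_0$.

For a function space $X$, set $\|F\|_{X_j}=\sum_{|\alpha|\le j}\|T^\alpha F\|_X$. Unlabelled norms are $L^2$ norms. Commuting derivatives and using the trace theorem gives
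$$\|\nabla F\|_{H^{-1}_j}+\|F\|_{H^{-1}_{j+1}}\lesssim\|F\|_{L^2_j},\qquad
\|F|_\Sigma\|_{H^{j+1/2}}\lesssim\|F\|_{H^1_j}\lesssim\|F\|_{H^{j+1}}. \tag{2.1}$$

For large $j$, the space $H^1_j$ is a subalgebra of $L^\infty$, and
$$\|cF\|_{L^2_j}\lesssim\|c\|_{H^1_j}\|F\|_{L^2_j},\qquad
\|cF\|_{L^2_j}\lesssim\|c\|_{H^j}\big(\|F\|_{L^2_j}+\|F\|_\infty\big). \tag{2.2}$$
To see this, apply Leibniz's rule. Put the derivative of $c$ in $L^\infty_r$, the derivative of $F$ in $L^2_r$, and the factor with fewer derivatives in $L^\infty_y$. In the second inequality this covers every term except $(T^\alpha c)F$ with $|\alpha|=j$, for which we use $\|F\|_\infty$.

Let $\Delta_0$ be the Laplacian of a smooth metric, and let $|\alpha|=j$. Then $[T^\alpha,\Delta_0]$ is a sum of second-order operators that annihilate constants, composed with $T^\beta$ for $|\beta|<j$. This and induction give
$$\|[T^\alpha,\Delta_0]M\|_{H^{-1}}\lesssim\|\nabla M\|_{L^2_{j-1}},\qquad
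\|\nabla M\|_{L^2_j}\lesssim\|\Delta_0M\|_{H^{-1}_j}. \tag{2.3}$$

## 3. Proof of Theorem 1

Near an interface $\Sigma'$, reparametrize the normal coordinate as $\varrho$ so that $dx=d\varrho\,dy$. A *chart* consists of the graphs $\varrho=\xi(y)$ with $\xi$ in a small ball of $H^{j_0}(\Sigma')$, where $j_0=j_0(d)$ is large.

If $\phi=\phi(y)$ near $\Sigma'$, then $\langle\chi,\phi\rangle=\text{const}-2\int\xi\phi\,dy$. Thus (1.4) gives an equation
$$d\xi=F(\xi)\,dt+\sum_iS_i(\xi)\,d\beta_i,\qquad F(\xi)=-A(\xi)\xi+F_0(\xi). \tag{3.1}$$
Here we write $\kappa=a^{pq}\nabla_p\nabla_q\xi+a^0$, with coefficients depending on $(y,\xi,\nabla\xi)$. The operator $A(\xi)$ is $-\frac\gamma2\Lambda a^{pq}\nabla_p\nabla_q$ multiplied by the area element.

Conversely, (3.1) implies (1.4). For general $\phi$, the second-order term in Itô's formula accounts for the normal derivative of $\phi$ in (1.4).

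**Lemma 3.** *For every integer $j\ge j_0$, the maps*
$$A:H^j\to\mathcal L(H^{j+1/2},H^{j-5/2}),\qquad F_0:H^j\to H^{j-5/2},\qquad (S_i):H^j\to\ell^2(H^{j-1})$$
*are smooth on the chart, jointly with translations of the $g_i$. Locally uniformly in $\xi\in H^{j+1/2}$,*
$$2(DF(\xi)\rho,\rho)_{H^{j-1}}+\sum_i\|DS_i(\xi)\rho\|^2_{H^{j-1}}\le-c\|\rho\|_{H^{j+1/2}}^2+C\|\rho\|^2_{H^{j-1}}. \tag{3.2}$$

*Proof.* Flatten the graph by an $H^{j+1/2}$ diffeomorphism that is affine in $\xi$. Elliptic regularity and the smoothness of operator inversion show that $B^\pm g\in H^{j-1}$ and $\Lambda^\pm\in\mathcal L(H^a,H^{a-1})$, for $\frac12\le a\le j$, depend smoothly on $\xi\in H^j$. This handles everything except $\mathfrak a$, which we need in $H^{j-3/2}$.

For $\mathfrak a$, flatten instead by $(\varrho,y)\mapsto(\varrho+c(\varrho)\xi(y),y)$, with $c$ a cutoff. The coefficients are then smooth in $\varrho$ with values in $H^{j-1}_y$. Let $w=(z-\Delta_D)^{-1}g$, with $z$ on a sectorial contour around the spectrum in $\operatorname{Re}z<0$. The energy estimate and induction on tangential derivatives give
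$$|z|\,\|w\|_{L^2_{j-1}}+|z|^{1/2}\|\nabla w\|_{L^2_{j-1}}\lesssim\|g\|_{L^2_{j-1}}.$$
The equation then bounds $\|\nabla^2w\|_{L^2_{j-2}}$ by the same quantity. Hence
$$\|\nabla w\|_{H^{j-3/2}(\Sigma')}\lesssim\|\nabla w\|_{L^2_{j-1}}^{1/2}\|\nabla w\|_{H^1_{j-2}}^{1/2}\lesssim|z|^{-1/4}\|g\|_{L^2_{j-1}}.$$
The contour integral for the semigroup now gives $\|B^{\pm\prime}_\lambda g\|_{H^{j-3/2}}\lesssim\lambda^{-3/4}e^{-c\lambda}\|g\|_{L^2_{j-1}}$. These bounds persist under small complex perturbations of the coefficients, so Cauchy's estimates give smooth dependence.

For smooth $\xi$, the operator $A(\xi)$ is pseudodifferential of order three, with principal symbol bounded below uniformly in the chart [T]. Gårding's inequality therefore holds with a uniform leading constant. It extends to $\xi\in H^j$ by density and the continuity of $A$. The remaining terms in (3.2) are at most $C\|\rho\|_{H^j}\|\rho\|_{H^{j+1/2}}$, and are absorbed by interpolation. ∎

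**Local existence and uniqueness.** We use the following case of [AV, Theorem 4.5]. Let $X_1\subset X_0$ be Hilbert spaces and $p>2$. Let $A$, $F_0$ and $(S_i)$ be Lipschitz from $X_{\rm tr}=(X_0,X_1)_{1-1/p,p}$ to $\mathcal L(X_1,X_0)$, $X_0$ and $\ell^2([X_0,X_1]_{1/2})$. Suppose $\xi_0$ is bounded in $X_{\rm tr}$ and $A(\xi_0)$ has stochastic maximal $L^p$-regularity. Then (3.1) has a unique local solution in $L^p_tX_1\cap C_tX_{\rm tr}$.

Take $p=12$, $X_1=H^{j+1/2}$ and $X_0=H^{j-5/2}$ with $j=j_0+5$, so that $X_{\rm tr}\subset H^j$. Choose a chart from a countable dense family in which $\xi_0$ is small, and cut off the coefficients. Then $A(\xi_0)$ is a positive multiple of $(1-\Delta_{\Sigma'})^{3/2}$ plus small and lower-order terms. It therefore has the required maximal regularity.

**Smoothness.** Suppose $\xi\in L^2_tH^{j+k+1/2}\cap C_tH^{j+k-1}$, where now $j=j_0$ and $k\ge5$. The height function $\xi^z$ of $\Gamma_t+z$ solves (3.1) with the $g_i$ translated.

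For $|\alpha|=k$, the function $\rho=\partial_z^\alpha\xi^z|_{z=0}$ solves the linearization of (3.1), with forcing terms that are multilinear in lower $z$-derivatives. In each such term at most one factor has order at least $k-2$, and that factor lies in $L^2_tH^{j+3/2}$. The other factors lie in $C_tH^{j+3/2}$.

The variational theory of coercive linear SPDEs [KR] applies by (3.2). Existence at level $j+1$ and uniqueness at level $j$ give $\rho\in L^2_tH^{j+3/2}\cap C_tH^j$. Translations span the tangent spaces, so these functions $\rho$ determine the $k$-th derivatives of $\xi$ modulo lower derivatives. Thus our assumption holds with $k+1$ in place of $k$. By induction, $\xi\in C_tC^\infty$.

**Maximality.** Patching local solutions gives a maximal one. If it stays in a compact set up to $\tau^*<\infty$, the coefficients of (1.4) stay bounded. Then $\chi_t$ converges weakly as $t\uparrow\tau^*$, so $\Gamma_t$ converges smoothly and the solution can be continued. This proves Theorem 1. ∎

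## 4. Set-up for Theorem 2

By tightness and stopping, we may assume that $\Gamma_t$ stays in a deterministic compact set for $t\le\tau$. Choose $r_0$ uniformly for this set, and use Section 2 with $\Sigma=\Gamma_0$. Changing $r$ in this way changes $v_0$ only by an exponentially small amount. Put
$$\Theta=\theta(r/\varepsilon),\qquad\zeta=\varepsilon^{-1}\theta'(r/\varepsilon).$$
Fix a large integer $m$, and then $\delta_0=\varepsilon^N$ with $N$ sufficiently large in terms of $m$. In Sections 4–7 we absorb $\varepsilon^\sigma$ into $W$ and the $g_i$.

### 4.1 Conventions

We write $F_{st}=F_t-F_s$, $\delta=t-s$, and $[F]_X=\sup\delta^{-1/2}\|F_{st}\|_X$. Constants in $\lesssim$ are independent of $\varepsilon$, but may depend on the limit path.

The notation $a\prec b$ means that, for every $\eta'>0$, with probability tending to one,
$$a\le\varepsilon^{-\eta'}b+\varepsilon^{1/\eta'}$$
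simultaneously for all times considered. Bounds on increments are understood after division by the indicated power of $\delta$. We omit terms that are $O(\varepsilon^\infty)$ in every $C^j$.

Call $F$ *moderate* if $\|F\|_{C^j}\prec\varepsilon^{-C-j}$ for all $j$, with $C$ independent of $j$. Interpolating with a very high norm gives Bernstein's inequality for moderate $F$:
$$\|F\|_{H^{a+b}}\prec\varepsilon^{-b}\|F\|_{H^a}\quad(b\ge0),\qquad\|\nabla F\|_\infty\prec\varepsilon^{-1}\|F\|_\infty . \tag{4.1}$$

**Lemma 4 (endpoint Young estimate).** *Let $F$ and $G$ be paths with Lipschitz constants at most $\varepsilon^{-C}$, where $F$ acts linearly on $G$. Suppose $\|F_{st}G_{tt'}\|\le a\delta$ whenever $t'-t=t-s=\delta$. Then*
$$\Big\|\int_s^tF\,dG-F_sG_{st}\Big\|\prec a\delta .$$

*Proof.* The dyadic Riemann sums of levels $j$ and $j+1$ differ by at most $\min(a\delta,\varepsilon^{-2C}2^{-j}\delta^2)$. Summing over $j$ loses a factor $O(|\log\varepsilon|)$. ∎

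### 4.2 A moving frame

Choose stopping times $\tau_i$, almost surely finitely many below $\tau$, between which $\Gamma_t$ stays in a compact part of one of finitely many charts. Moving points along the $\varrho$-lines of the current chart gives parametrizations $P_t:\Sigma\to\Gamma_t$. They are Hölder in time of every order below $\frac12$, in every $C^j$.

For $F=P$ or $F=W$, define $\hat F$ by $\delta_0\partial_t\hat F=F-\hat F$ and $\hat F_0=F_0$. Then
$$\|F-\hat F\|_{C^j}\prec\delta_0^{1/2},\qquad[\hat F]_{C^j}\prec1 .$$
The function $\hat u=u-(W-\hat W)$ satisfies exactly
$$\partial_t\hat u=\Delta\mu+\partial_t\hat W.$$
We may compute $\mu$ from $\hat u$ instead of $u$. For large $N$ the error is $\prec\varepsilon^5$ in $C^{m+2}$, which is smaller than every bound on $\mu$ used below.

Let $\hat n$ be the normal of $\hat P_t(\Sigma)$, and set $\Pi_t=\hat P_t(y)+d_\Sigma\,\hat n_t(y)$. There are adapted diffeomorphisms $\Psi_t$ of $\mathbb T$, piecewise $C^1$ in time, such that
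$$\Psi_0=\mathrm{id},\qquad \Psi_t=\Pi_t\ \text{ on }|d_\Sigma|\le6r_0,\qquad \|\Psi^{\pm1}\|_{C^j}\lesssim1,\qquad[\Psi]_{C^j}\prec1.$$
To construct them, refine the $\tau_i$ until $\Pi_t\Pi_{\tau_i}^{-1}$ is $C^1$-close to the identity on $[\tau_i,\tau_{i+1}]$. Cut this map off outside the collar and compose it with $\Psi_{\tau_i}$. This works with probability tending to one; otherwise we stop when it fails.

Let $\ell_0=\varepsilon\log^2\varepsilon$, and let $c\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. Extend functions from $\Sigma$ by
$$\mathcal E\phi=c(rD)\phi,\qquad D=\min\big(r_0^{-1}+\sqrt{-\Delta_\Sigma},\ \ell_0^{-1}\big).$$
Then $\mathcal E\phi=\phi$ for $|r|\le\ell_0$, and outside this layer $\zeta=O(\varepsilon^\infty)$. Eigenfunction expansion and (4.1) give, for moderate $\phi$ and $i=0,1$,
$$\|r^i\mathcal E\phi\|_{H^j}\lesssim\|\phi\|_{H^{j-i-1/2}}+\ell_0^{i+1/2}\|\phi\|_{H^j}\prec\|\phi\|_{H^{j-i-1/2}}. \tag{4.2}$$

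Suppose that $\Gamma^\varepsilon=\{\hat u=0\}$ is parametrized by $P^\varepsilon=\hat P+h\hat n$, and let $n$ be its normal. Define
$$\Phi=\Psi+\mathcal E(h\hat n)+r\mathcal E(n-\hat n),\qquad v=\hat u\circ\Phi-\Theta .$$
Then $v|_\Sigma=0$. In the layer, $\Phi=P^\varepsilon+rn$, so $(r,y)$ are exact normal coordinates for $\Gamma^\varepsilon$ there.

### 4.3 The bootstrap

With suprema and seminorms taken up to the current time, set
$$\mathcal N=1+\sup\|h\|_{H^{m+2}}+\varepsilon^{-1/2}\sup\|v\|_{H^1_m}+[h]_{H^{m+1/2}}+[v]_{L^2_m}.$$
Put $\ell=\varepsilon^{\nu/(8m+16)}$. Let $\tau_\varepsilon\le\tau$ be the first time at which one of the following fails:

- **(a)** $\|u\|_\infty<2$;
- **(b)** $\Gamma^\varepsilon$ is a graph as above, on which $\varepsilon\,\hat n\cdot\nabla\hat u>\frac12$;
- **(c)** $\mathcal N^3<\ell^{-1/6}$;
- **(d)** $\|h\|<\varepsilon^{\nu/2}$.

From now on we work up to $\tau_\varepsilon$.

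First, $\|u\|_{C^j}\prec\varepsilon^{-j}$ for all $j$. Indeed, in the variables $x/\varepsilon$ and $t/\varepsilon^3$, the drift is $-\Delta^2u+\Delta f(u)$. Subtract the increment of $W$ on each unit time interval. Since $\|\nabla^3e^{-t\Delta^2}\|_{L^\infty\to L^\infty}\lesssim t^{-3/4}$, Duhamel's formula gains one derivative at a time, starting from (a). In particular, the solution exists as long as (a) holds.

By (b) and the implicit function theorem, $h$ is moderate, and hence so is $\Phi$. Interpolating (c) and (d) gives $\|h\|_{H^{m+3/2}}\le\ell^2\mathcal N\le\ell$. By (4.2),
$$\|\Phi-\Psi\|_{H^{m+2}}\prec\ell,\qquad[\Phi]_{H^{m+1}}\prec\mathcal N . \tag{4.3}$$
Thus $\Phi$ is a diffeomorphism. By (4.1), $\|D\Phi\|_{C^j}\prec\varepsilon^{-j}$, so $v$ is moderate. The time derivatives of $h$, $\Phi$ and $v$ are moderate too, so (4.1) applies to their difference quotients.

Let $G$ be the pullback of the Euclidean metric by $\Phi$. We keep the notation $\mu$ for $\mu\circ\Phi$, and write $\dot W$ for $(\partial_t\hat W)\circ\Phi$. With $V=n\cdot\partial_tP^\varepsilon$ and $\mathbf b=D\Phi^{-1}\partial_t\Phi$, the equation becomes
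$$\partial_tv=\Delta_G\mu+\dot W+V\zeta+\mathbf b\cdot\nabla v, \tag{4.4}$$
$$\mu=-\varepsilon\zeta\Delta_Gr-\varepsilon\Delta_Gv+\varepsilon^{-1}\big(f'(\Theta)v+3\Theta v^2+v^3\big). \tag{4.5}$$

## 5. A linear estimate

Fix a time $t_0$. Let $G_0$ be the metric pulled back by $\Psi_{t_0}$, with Laplacian $\Delta_0$. In this section, gradients and integrals refer to $G_0$. Define
$$L=-\varepsilon\Delta_0+\varepsilon^{-1}f'(\Theta)-\sqrt2\,\Theta\,\Delta_0r .$$
The identities $\theta''=-\sqrt2\theta\theta'$ and $\theta'''=f'(\theta)\theta'$ give
$$\langle LU,U\rangle=\int\varepsilon\zeta^2|\nabla(U/\zeta)|^2+\varepsilon^{-1}f'(\Theta)(1-|\nabla r|^2)U^2\ \ge0. \tag{5.1}$$
For a function $k$ on $\Sigma$, extended along normals and cut off away from $\Sigma$, they also give
$$L(k\zeta)=-\varepsilon\zeta\Delta_0k . \tag{5.2}$$

Define the norms
$$\|U\|_E^2=\langle LU,U\rangle+\|U\|^2_{H^{-1}},\qquad\|q\|_Q=\varepsilon^{1/2}\|q\|_{H^1}+\|q\|_{L^2(\Sigma)},$$
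and let $E^*$ be the dual of $E$ under the $L^2$ pairing. Integration along normals gives $\int\zeta q^2\lesssim\|q\|_Q^2$. Hence multiplication by $\Theta$ is bounded on $Q_j$.

### 5.1 Static estimates

**Lemma 5.** *Let $q$ and $U=k\zeta+w$ be moderate, with $w|_\Sigma=0$, and let $|\alpha|=j$. Then*
$$\|k\|_{H^1}+\varepsilon^{-1/2}\|w\|\prec\|U\|_E\prec\|k\|_{H^1}+\varepsilon^{-1/2}\|w\|, \tag{5.3}$$
$$\|k\|_{H^{j-1/2}}\prec\|k\zeta\|_{H^{-1}_j}\prec\|k\|_{H^{j-1/2}}, \tag{5.4}$$
$$\|q\|_{E^*}+\|Tq\|_{E^*}\lesssim\|q\|_Q\prec\varepsilon^{-1/2}\|q\|, \tag{5.5}$$
$$\varepsilon^{-1/2}\|\nabla w\|\prec\varepsilon^{1/2}\|\nabla LU\|+\|U\|_{E_1}, \tag{5.6}$$
*and, for $j\ge1$,*
$$\|[T^\alpha,L]U\|_{E^*}\prec\|U\|_{E_{j-1}}, \tag{5.7}$$
$$\|[T^\alpha,L]U\|_Q+\|LU\|_{Q_{j-1}}\prec\|k\|_{H^{j+1}}+\varepsilon^{-1/2}\|w\|_{H^1_{j-1}}. \tag{5.8}$$
*The upper bound in (5.3) does not require $w|_\Sigma=0$.*

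*Proof.* **(5.4).** The upper bound is the trace theorem on the level sets of $r$. For the lower bound with $j=0$, test against $\mathcal E(1-\Delta_\Sigma)^{-1/2}k$ divided by the volume density, and use (4.2). Then apply this to $T^\alpha k$.

**(5.3).** The upper bound follows from (5.1) and (4.1). For the lower bound, first let $U$ be any smooth function. Along a normal line,
$$w(x)=\int_0^x\frac{\zeta(x)}{\zeta(x')}\,\big(\zeta\,\partial(U/\zeta)\big)(x')\,dx' .$$
Where $|\nabla r|\ge\frac12$, the kernel is at most $4e^{-|x-x'|/2\varepsilon}$. Elsewhere the second term of (5.1) controls $U$. Thus $\|w\|\lesssim\varepsilon^{1/2}\|U\|_E$.

Let $k_1=\int U\zeta\,dr/\int\zeta^2dr$, integrating over $|r|\le r_0$. Then $\|k_1-k\|\lesssim\varepsilon^{1/2}\|w\|\lesssim\varepsilon\|U\|_E$. Also $\|\nabla k_1\|\lesssim\|U\|_E$ by (5.1). The mean of $k_1$ on each component of $\Sigma$ is controlled by $\|U\|_{H^{-1}}+\|w\|$. Therefore every smooth $U$ satisfies
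$$\|k_1\|_{H^1}+\varepsilon^{-1/2}\|U-k_1\zeta\|\lesssim\|U\|_E . \tag{5.9}$$
For moderate $U$, applying (4.1) to $k_1-k$ completes the proof.

**(5.5).** Split the test function as in (5.9), and integrate $T$ by parts against $k_1\zeta$. The last inequality follows from (4.1). The same splitting shows that
$$\|q\|_{E^*}\lesssim\varepsilon^{1/2}\|q\|\quad\text{if }q=0\text{ on }|r|\le r_0/2. \tag{5.10}$$

**(5.6).** On the real line, let $\mathsf L=-\partial_z^2+f'(\theta)$. Let $w$ have compact support, with $w(0)=0$, and put $p=\mathsf Lw$. We claim that $\|w'\|\lesssim\|p'\|$.

Since $\int p\theta'=0$, we have $|p(z)|\lesssim(1+|z|)^{1/2}\|p'\|$. Hence
$$\mathsf L(w-p/2)=\tfrac12p''-\tfrac12(f'(\theta)-2)p$$
has $H^{-1}$ norm $\lesssim\|p'\|$, and $|(w-p/2)(0)|\lesssim\|p'\|$. The operator $\mathsf L:H^1\to H^{-1}$ is Fredholm with kernel $\mathbb R\theta'$, and $\theta'(0)\neq0$. So $\|w-p/2\|_{H^1}\lesssim\|p'\|$, which proves the claim.

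Apply the claim on each normal line to $w$, cut off between $|r|=2r_0$ and $|r|=3r_0$. By (4.1), the other terms of $\varepsilon L$ and the cutoff contribute $\prec\|w\|_{L^2_1}$. Thus $\|\nabla w\|\prec\varepsilon\|\nabla Lw\|+\|w\|_{L^2_1}$. Finally, $\varepsilon^{1/2}\|\nabla L(k\zeta)\|\prec\|k\|_{H^2}$ by (5.2), and (5.3) gives (5.6).

**(5.7) and (5.8).** By (5.2), $[T^\alpha,L](k\zeta)$ is $\varepsilon\zeta$ times a tangential operator of order $j+1$ applied to $k$. The function $[T^\alpha,L]w$ is a sum of terms
$$T(\varepsilon c\nabla T^\beta w),\qquad\varepsilon c\nabla T^\beta w,\qquad c\,\Theta T^\beta w,\qquad\varepsilon\tilde c\,\nabla^2T^\beta w,$$
where $|\beta|<j$, the coefficients are smooth, and $\tilde c=0$ on $|r|\le r_0/2$. Both commutator bounds follow from (4.1), (5.3), (5.5) and (5.10). The bound on $LU$ follows in the same way, using $\|w/\varepsilon\|_Q=\varepsilon^{-1/2}\|w\|_{H^1}$. ∎

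### 5.2 Evolution estimates

Below, $U$ is defined on a time interval of length at most $\ell$ and vanishes at its left endpoint. The functions $U$, $\partial_tU$, $\partial_tX$ and $q$ are moderate.

**Lemma 6.** *Let $\partial_tU=\Delta_0LU+\partial_tX$, and let $R\ge1$.*

1. *If $X_{st}=a+\Delta_0p$ with $\|a\|_{H^{-1}}\le R\delta^{1/2}$ and $\|p\|_{E^*}\le R\delta$, then $\|U\|_E+[U]_{H^{-1}}\prec R$.*
2. *If $X_{st}=a+b$ with $\|a\|_E\le R\delta^{1/2}$ and $\|b\|_{H^{-1}}\le R\delta$, then $\|\nabla LU\|+[U]_E\prec R$.*

*Proof.* The projection along $\zeta$ onto mean-zero functions is bounded on $H^{-1}$ and on $E$, and $L\zeta=O(\varepsilon^\infty)$. So we may assume that all means vanish.

The operator $\mathcal A=-\Delta_0L$ is nonnegative and self-adjoint on mean-zero $H^{-1}$. Let $\mathcal V_i$ be the scale with norms $\|(1+\mathcal A)^{i/2}\cdot\|_{H^{-1}}$, so that $\mathcal V_1=E$. The two hypotheses say, for $i=0$ and $i=1$ respectively, that $X_{st}$ is $O(R\delta^{1/2})$ in $\mathcal V_i$ plus $O(R\delta)$ in $\mathcal V_{i-1}$.

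Taking the left endpoint to be $0$, we have
$$U_t=e^{-t\mathcal A}X_{0t}+\int_0^t\mathcal Ae^{-\delta\mathcal A}X_{t-\delta,t}\,d\delta .$$
In $\mathcal V_{i+1}$ the integrand is $O(\min(R/\delta,\varepsilon^{-C}\delta^{-1/2}))$. Hence $\|U\|_{\mathcal V_{i+1}}\prec R$.

The same formula on $[s,t]$, estimated in $\mathcal V_i$, gives $\|U_t-e^{-\delta\mathcal A}U_s\|_{\mathcal V_i}\lesssim R\delta^{1/2}$. Also $\|(e^{-\delta\mathcal A}-1)U_s\|_{\mathcal V_i}\le\delta^{1/2}\|U_s\|_{\mathcal V_{i+1}}$. These give the Hölder bound. ∎

**Proposition 7.** *Let $\partial_tU=\Delta_0(LU+q)+\partial_tX$, with $\|q\|_{Q_m}\prec1$. Suppose each increment has two decompositions $X_{st}=a+b=a'+b'$ such that*
$$\|a\|_{H^{-1}_{m+1}}\prec\delta^{1/2},\qquad\|b\|_{H^{-1}_m}\prec\ell^{-1/6}\delta, \tag{5.11}$$
$$\|a'\|_{E_m}\prec\varepsilon^{-1/2}\delta^{1/2},\qquad\|b'\|_{H^{-1}_m}\prec\varepsilon^{-1/2}\delta . \tag{5.12}$$
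*Then, writing $U=k\zeta+w$ with $w|_\Sigma=0$,*
$$\|k\|_{H^{m+2}}+\varepsilon^{-1/2}\|w\|_{H^1_m}+[k]_{H^{m+1/2}}+[w]_{L^2_m}\prec1 .$$

*Proof.* Put $M=\int(LU+q)\,dt$. For $|\alpha|=j$,
$$\partial_tT^\alpha U=\Delta_0LT^\alpha U+\Delta_0\big([T^\alpha,L]U+T^\alpha q\big)+\partial_t\big([T^\alpha,\Delta_0]M+T^\alpha X\big).$$

**First induction.** We show that $\|U\|_{E_j}+[U]_{H^{-1}_j}\prec1$ for $j\le m+1$, using Lemma 6(1).

By (5.5) and (5.7), $[T^\alpha,L]U+T^\alpha q$ is $\prec1$ in $E^*$. Since $\Delta_0M_{st}=U_{st}-X_{st}$, (2.3) gives
$$\|[T^\alpha,\Delta_0]M_{st}\|_{H^{-1}}\lesssim\|U_{st}-X_{st}\|_{H^{-1}_{j-1}}\prec\delta^{1/2}.$$
The term $T^\alpha a$ is admissible. Because $\delta\le\ell$, so is $T^\alpha b$ when $j\le m$.

For $j=m+1$, write $T^\alpha b=T\Delta_0p$ with $\|p\|_{H^1}\prec\ell^{-1/6}\delta$. Let $p_1$ be a standard extension of the part of $p|_\Sigma$ with frequencies at most $\ell^{-1/3}$. Then
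$$\|p_1\|_{H^2}\lesssim\ell^{-1/3}\|p\|_{H^1}\prec\delta^{1/2},\qquad\|p-p_1\|_Q\lesssim(\varepsilon^{1/2}+\ell^{1/6})\|p\|_{H^1}\prec\delta .$$
By (5.5), the decomposition $T^\alpha b=([T,\Delta_0]p+\Delta_0Tp_1)+\Delta_0T(p-p_1)$ is admissible. This completes the induction. In particular, $\|k\|_{H^{m+2}}\prec1$.

**Second induction.** We show that $\varepsilon^{-1/2}\|w\|_{H^1_j}+[w]_{L^2_j}\prec1$ for $j\le m$. By (5.8), (2.3) and the inductive hypothesis, both $\Delta_0([T^\alpha,L]U+T^\alpha q)$ and $[T^\alpha,\Delta_0]\partial_tM$ are $\prec\varepsilon^{-1/2}$ in $H^{-1}$. Lemma 6(2) and (5.12) give
$$\|\nabla LT^\alpha U\|+[T^\alpha U]_E\prec\varepsilon^{-1/2}.$$
Now apply (5.6) and (5.3).

Finally, (5.4) and (2.1) give $[k]_{H^{m+1/2}}\prec[U]_{H^{-1}_{m+1}}+[w]_{L^2_m}\prec1$. ∎

## 6. The nonlinear estimate

**Proposition 8.** *Up to time $\tau_\varepsilon$, we have $\mathcal N\prec1$ and $[\int\nabla\mu\,dt]_{L^2}\prec1$.*

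*Proof.* Work on an interval $[t_0,t_0+\ell]$. By (4.3),
$$\|G-G_0\|_{H^{m+1}}\prec\ell^{1/2},\qquad[G]_{H^m}\prec\mathcal N. \tag{6.1}$$
Set $U=v-h\zeta$ and $q=\mu-LU$. Then (4.4) reads $\partial_tU=\Delta_0(LU+q)+\partial_t(X^1+X^2)$, where
$$\partial_tX^1=\dot W+(V-\partial_th)\zeta+\mathbf b\cdot\nabla v,\qquad\partial_tX^2=(\Delta_G-\Delta_0)\mu .$$
We check the hypotheses of Proposition 7, using (c) throughout.

**Step 1: the term $q$.** By (4.5) and (5.2),
$$q=-\varepsilon\zeta(\Delta_Gr+\Delta_0h)-\varepsilon(\Delta_G-\Delta_0)v+\sqrt2\,\Theta(\Delta_0r)v+\varepsilon^{-1}(3\Theta v^2+v^3).$$
In the layer, $\Delta_Gr$ is, up to sign, the mean curvature of a parallel surface of $\Gamma^\varepsilon$. It is a smooth function of $(r,y,h,\nabla h,\nabla^2h)$ and of the frame. At $r=0$, $h=0$, $t=t_0$, its linearization has principal part $-\Delta_0h$. Moser's inequality therefore gives, for $|r|\le\ell_0$,
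$$\|\Delta_Gr+\Delta_0h\|_{H^m(\Sigma)}\prec1+\|h\|_{H^{m+1}}+\ell^{1/2}\|h\|_{H^{m+2}}\prec1 .$$
By (5.5), the first term of $q$ is $\prec1$ in $Q_m$. By (5.5), (2.2) and (4.1), the second is $\prec\varepsilon^{-1/2}\|G-G_0\|_{H^{m+1}}\|v\|_{H^1_m}\prec1$.

The remaining terms are $\prec\varepsilon^{1/2}\mathcal N^2$, because $\|v/\varepsilon\|_{Q_m}\le\mathcal N$ and $Q_m$ is a module over $H^1_m$. Together with (5.8), this gives
$$\|q\|_{Q_m}\prec1,\qquad\|\mu\|_{Q_m}\prec\mathcal N . \tag{6.2}$$

**Step 2: the term $X^1$.** For a function given as $a=k\zeta+w$, with no condition on $w|_\Sigma$, put $|a|=\|k\|_{H^{m+1/2}}+\|w\|_{L^2_m}$. For moderate $k$ and $w$, (2.1), (5.3) and (5.4) give
$$\|a\|_{H^{-1}_{m+1}}+\varepsilon^{1/2}\|a\|_{E_m}+\|a\|_{L^1_m}\prec|a| . \tag{6.3}$$
We claim that
$$X^1_{st}=a+b,\qquad|a|\prec\delta^{1/2},\qquad\|b\|_{H^{-1}_m}\prec\mathcal N^3\delta . \tag{6.4}$$
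Apply Lemma 4 to each of the three terms, putting the leading increment in $a$ and the remainder in $b$.

- *Noise.* The leading increment $\hat W_{st}\circ\Phi_s$ is $\prec\delta^{1/2}$ in $H^m$. The remainder is $\prec\mathcal N\delta$ in $H^m$.

- *Normal velocity.* We have $V-\partial_th=n\cdot(\partial_t\hat P+h\,\partial_t\hat n)+(n\cdot\hat n-1)\partial_th$. The leading increment is $\prec(1+\ell\mathcal N)\delta^{1/2}$ in $H^{m+1/2}$. All integrands and integrators have $[\,\cdot\,]_{H^{m-1/2}}\prec\mathcal N$, so (5.4) bounds the remainder.

- *Transport.* Write $\mathbf b\cdot\nabla v=F\cdot\partial_t\Phi$ with $F=D\Phi^{-\top}\nabla v$. The leading increment is $\prec\varepsilon^{1/2}\mathcal N^2\delta^{1/2}$ in $L^2_m$. In $F_{st}\cdot\Phi_{tt'}$, the part containing the increment of $D\Phi^{-\top}$ is $\prec\mathcal N^3\delta$ in $L^2_{m-1}\subset H^{-1}_m$. The other part is $c\cdot\nabla v_{st}=\operatorname{div}(cv_{st})-v_{st}\operatorname{div}c$, with $\|c\|_{H^{m+1}}\prec\mathcal N\delta^{1/2}$. By (2.1) and (2.2), it is $\prec\mathcal N^2\delta$ in $H^{-1}_m$.

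This proves (6.4). Hence $X^1$ satisfies both (5.11) and (5.12).

**Step 3: the term $X^2$.** Write $\Delta_GM=\operatorname{div}(G^{-1}\nabla M)+c(G,\nabla G)\cdot\nabla M$. For any two of our metrics, (2.1) and (2.2) give
$$\|(\Delta_G-\Delta_{G'})M\|_{H^{-1}_m}\lesssim\|G-G'\|_{H^{m+1}}\|\nabla M\|_{L^2_m}, \tag{6.5}$$
$$\|(\Delta_G-\Delta_{G'})M\|_{H^{-1}_j}\lesssim\|G-G'\|_{H^j}\big(\|\nabla M\|_{L^2_j}+\|\nabla M\|_\infty\big),\quad j=m,m+1. \tag{6.6}$$
By (6.1), (6.2) and (6.5), $X^2$ satisfies (5.12) with $a'=0$.

For (5.11), let $\tilde\Delta_GM=\Delta_GM-\int M$ and $\mathcal R_t=\tilde\Delta_{G_t}^{-1}$. By (2.3), (6.5) and a Neumann series, $\mathcal R_t$ is bounded from $H^{-1}_m$ to $H^1_m$. We claim that $M=\mathcal R_ta$ satisfies
$$\|\nabla M\|_\infty+\|\nabla M\|_{L^2_{m+1}}\prec|a| . \tag{6.7}$$
Solving the equation for $\partial_r^2M$ and using (6.3) bounds $\nabla^2M$ in $L^1_d$. This bounds $\nabla M$ in $W^{1,1}_rW^{d,1}_y\subset L^\infty$ in the collar; outside it, the usual Sobolev embedding applies. The second bound follows from (2.3) and (6.6) by absorption.

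Put $Z=U-X^1$, so that $\partial_tZ=\Delta_G\mu$. Then $X^2=\int K\,dZ$, where
$$K_t=(\Delta_{G_t}-\Delta_0)\mathcal R_t,\qquad K_{st}=\tilde\Delta_{G_0}\mathcal R_t(\Delta_{G_t}-\Delta_{G_s})\mathcal R_s .$$
From (6.1) and (6.5)–(6.7),
$$\|K_ta\|_{H^{-1}_{m+1}}\prec\ell^{1/2}|a|,\qquad\|K_{st}a\|_{H^{-1}_m}\prec\mathcal N\delta^{1/2}|a|,\qquad\|K_tb\|_{H^{-1}_m}\prec\|b\|_{H^{-1}_m}.$$
By (6.4), $Z_{st}=a+b$ with $|a|\prec\mathcal N\delta^{1/2}$ and $\|b\|_{H^{-1}_m}\prec\mathcal N^3\delta$. Lemma 4 now shows that $X^2_{st}-K_sa$ is $\prec\mathcal N^3\delta$ in $H^{-1}_m$. This gives (5.11).

**Step 4: conclusion.** Let $\vartheta(t)$ vanish at $t_0$, equal $1$ after $t_0+\ell/4$, and satisfy $|\vartheta'|\lesssim\ell^{-1}$. For $t_0=0$, take $\vartheta\equiv1$ instead.

Apply Proposition 7 to $\vartheta(U-v_0)$. The term $Lv_0$ joins $q$, by (5.8). Integration by parts shows that $\int\vartheta\,dX$ inherits (5.11) and (5.12). The extra forcing $\vartheta'(U-v_0)$ is $\prec1$ in $H^{-1}_m$, since $\|h\|_{H^m}+\|v\|_{L^2_m}\lesssim\ell$.

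Varying $t_0$ bounds the suprema in $\mathcal N$ and the Hölder quotients with $\delta\le\ell/2$. The other quotients are $\lesssim\ell^{-1/2}\sup(\|h\|_{H^{m+1/2}}+\|v\|_{L^2_m})\lesssim1$. Thus $\mathcal N\prec1$.

Step 2 did not use $\delta\le\ell$, so $[Z]_{H^{-1}}\prec1$ on $[0,\tau_\varepsilon]$. Since $\nabla\mu=\nabla\mathcal R_t\partial_tZ$ and $[\mathcal R]_{\mathcal L(H^{-1},H^1)}\prec1$, Lemma 4 gives the last assertion. ∎

## 7. The effective equation

**Proposition 9.** *There is $k_0=k_0(d)$ such that, up to $\tau_\varepsilon$, the interfaces $\Gamma^\varepsilon$ satisfy the integrated form of (1.4) with an error $\prec\varepsilon^{1/2}$, uniformly over $\|\phi\|_{H^{k_0}}\le1$.*

*Proof.* All geometric operators now refer to $\Gamma=\Gamma^\varepsilon$, and we identify functions with their pullbacks by $\Phi$. Write $\|F\|_\star=\sup\|F\|+[F]$, in the norm indicated. Write $F\approx0$ if $\sup_t|\int_0^tF|\prec\varepsilon^{1/2}$. Lemma 4 gives the rule
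$$\|F\|_\star\,\|\tilde F\|_\star\prec\varepsilon^{1/2}\quad\Longrightarrow\quad F\,\partial_t\tilde F\approx0 . \tag{7.1}$$

By Proposition 8, (4.1), (4.5) and (6.2),
$$\|v\|_{H^1}+\|v\|_\infty\prec\varepsilon^{1/2},\qquad[v]_{L^2}+\|\mu-2v/\varepsilon\|+\|\mu\|_{H^1(\Sigma)}\prec1 . \tag{7.2}$$
Here we also used Hardy's inequality $\|\zeta v\|\lesssim\|v\|_{H^1}$.

For $m$ and $k_0$ large, the quantities $\Phi$, $n$, $\psi^\pm$, $\Lambda\phi$ and the area element all have $\|\cdot\|_\star\prec1$ in $C^4$. The bounds (1.3) persist for small complex $C^2$ perturbations of the metric. By Cauchy's estimates, they also hold for derivatives with respect to $G$.

Set $Y_\lambda^\pm=B_\lambda^\pm v$, $Y^\pm=Y^\pm_0$ and $Y=Y^++Y^-$. By (4.4),
$$\partial_tY^\pm_\lambda=B^\pm_\lambda(\Delta_G\mu+\dot W+V\zeta)+\mathsf T^\pm_\lambda\partial_t\Phi, \tag{7.3}$$
where $\mathsf T_\lambda^\pm\partial_t\Phi=B^\pm_\lambda(\mathbf b\cdot\nabla v)+(\partial_tB^\pm_\lambda)v$ is bilinear in $v$ and $\partial_t\Phi$.

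We repeatedly use one consequence of (7.2). A quantity that is linear and bounded in $v\in L^2$ has supremum $\prec\varepsilon^{1/2}$ and Hölder seminorm $\prec1$. A product of two such quantities therefore has $\|\cdot\|_\star\prec\varepsilon^{1/2}$.

**Step 1: curvature.** Multiply (4.5) by $\zeta$ and integrate in $r$. The contribution of $-\varepsilon\partial_r^2v+\varepsilon^{-1}f'(\Theta)v$ vanishes. The other terms containing $v$ are $\prec\varepsilon$ in $L^2(\Sigma)$, because $v|_\Sigma=0$ and $\|v\|_{H^1_m}\prec\varepsilon^{1/2}$. Since $\Delta_Gr=-\kappa+O(r)$,
$$\Big\|\tfrac12\int\zeta\mu\,dr-\gamma\kappa\Big\|_{L^2(\Sigma)}\prec\varepsilon .$$
The map $M\mapsto M|_\Sigma-\frac12\int\zeta M\,dr$ is bounded in $L^2(\Sigma)$ by $C\varepsilon^{1/2}\|\nabla M\|$. Apply it to $M=\int\mu\,dt$. Proposition 8 and (7.1) give
$$\int_\Gamma\mu\,\Lambda\phi\approx\gamma\int_\Gamma\kappa\,\Lambda\phi . \tag{7.4}$$

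**Step 2: mass balance.** Define $JV=B(V\zeta)-2V$. Since $\mathcal H$ maps $H^{1/2}$ to $H^1$, the same trace estimate gives $\|J\|_\star\prec\varepsilon^{1/2}$ in $\mathcal L(L^2,H^{-1/2})$.

Test (4.4) against $\mathcal H\phi$. The expression $\partial_tv-\mathbf b\cdot\nabla v$ is the time derivative of $v$ in the original coordinates, and $\partial_t\langle v,\mathcal H\phi\rangle\approx0$. Using (1.2) and (7.4), we obtain
$$\partial_t\langle\chi,\phi\rangle=-2\int_\Gamma V\phi\approx\int_\Gamma\Big(-\gamma\kappa\Lambda\phi+\phi B\dot W+\sum_\pm\psi^\pm Y^\pm V\Big). \tag{7.5}$$

Summing (7.3) over both signs at $\lambda=0$ gives
$$2V=\partial_tY-B\dot W+\Lambda\mu-JV-(\mathsf T^+_0+\mathsf T^-_0)\partial_t\Phi .$$
Insert this in the last term of (7.5). In $H^{1/2}$, the factor $\psi^\pm Y^\pm$ has supremum $\prec\varepsilon^{1/2}$ and Hölder seminorm $\prec1$. So the terms with $\Lambda\mu$ and $JV$ are $\approx0$. After an integration by parts, $\mathsf T_0^\pm$ is bounded from $v\in L^2$ to $H^{-1/2}$, so these terms are $\approx0$ as well.

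By (7.1), $\partial_t(Y^\pm)^2$ and $\partial_t(Y^+Y^-)$ are also $\approx0$ when integrated against $\psi^\pm$. Since $\psi^+-\psi^-=\Lambda\phi$, we are left with
$$\sum_\pm\int_\Gamma\psi^\pm Y^\pm V\approx\frac12\int_\Gamma\Lambda\phi\;Y^+\partial_tY^--\frac12\sum_\pm\int_\Gamma\psi^\pm Y^\pm B\dot W . \tag{7.6}$$

**Step 3: the area term.** The function $\mu-\mathcal H\mu$ vanishes on $\Gamma$, so $B^\pm_\lambda\Delta_G\mu=B^{\pm\prime}_\lambda(\mu-\mathcal H\mu)$. Thus (7.3) becomes
$$\partial_tY^\pm_\lambda=\frac2\varepsilon Y^{\pm\prime}_\lambda+B^\pm_\lambda\dot W+\mathsf e^\pm_\lambda, \tag{7.7}$$
$$\mathsf e^\pm_\lambda=B^{\pm\prime}_\lambda(\mu-2v/\varepsilon-\mathcal H\mu)+B^\pm_\lambda(V\zeta)+\mathsf T^\pm_\lambda\partial_t\Phi .$$
Define the corrector $\mathcal C=\int_{\varepsilon^2}^\infty Y^+_\lambda Y^{-\prime}_\lambda d\lambda$. Integration by parts in $\lambda$ gives
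$$Y^+_{\varepsilon^2}\,\partial_tY^-_{\varepsilon^2}=-\partial_t\mathcal C+\int_{\varepsilon^2}^\infty\big(Y^{-\prime}_\lambda\partial_tY^+_\lambda-Y^{+\prime}_\lambda\partial_tY^-_\lambda\big)d\lambda . \tag{7.8}$$
When (7.7) is inserted here, the two terms with the factor $2/\varepsilon$ cancel exactly.

We estimate the errors in $L^1(\Gamma)$, suppressing the factors $e^{-c\lambda}$. By (1.3), in $L^2(\Gamma)$,
$$\|Y^{\pm\prime}_\lambda\|\prec\varepsilon^{1/2}\lambda^{-1/4},\qquad[Y^{\pm\prime}_\lambda]\prec\lambda^{-3/4}.$$
The three parts of $\mathsf e^\pm_\lambda$ satisfy the following bounds in $L^2(\Gamma)$.

- The first is $\prec\lambda^{-3/4}$, by (7.2).
- Since $\|k\zeta\|_{H^{-1}(\Omega^\pm)}\lesssim\varepsilon^{1/2}\|k\|$, the operator $k\mapsto B^\pm_\lambda(k\zeta)$ has $\|\cdot\|_\star\prec\varepsilon^{1/2}\lambda^{-1/4}$. It is applied to $V=n\cdot\partial_t\Phi|_\Sigma$.
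- The coefficient $\mathsf T^\pm_\lambda$ has supremum $\prec\varepsilon^{1/2}$ and Hölder seminorm $\prec\lambda^{-1/4}$.

Multiply by $Y_\lambda^{\mp\prime}$. The first part is then $\prec\varepsilon^{1/2}/\lambda$. The other two are $\partial_t\Phi$ times a coefficient with $\|\cdot\|_\star\prec\varepsilon^{1/2}/\lambda$. Integration over $\lambda\ge\varepsilon^2$ costs only a logarithm, so all three are $\approx0$.

Moreover, $\|\mathcal C\|_\star\prec\varepsilon^{1/2}$ in $L^1$, and $\|Y^\pm_{\varepsilon^2}-Y^\pm\|_\star\prec\varepsilon^{1/2}$ in $L^2$. Combining (7.5)–(7.8),
$$\partial_t\langle\chi,\phi\rangle\approx-\gamma\int_\Gamma\kappa\Lambda\phi+\mathcal G(\partial_t\hat W),\qquad\mathcal G(g)=\langle\mathcal H\phi,g\rangle+\mathcal Q(v,g), \tag{7.9}$$
where
$$\mathcal Q(v,g)=\frac12\int_\Gamma\Lambda\phi\int_{\varepsilon^2}^\infty\big(B^+_\lambda g\,B^{-\prime}_\lambda v-B^-_\lambda g\,B^{+\prime}_\lambda v\big)d\lambda-\frac12\sum_\pm\int_\Gamma\psi^\pm B^\pm v\,Bg .$$
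The form $\mathcal Q$ is uniformly bounded on $L^2\times L^2$.

**Step 4: return to the Itô integral.** In the original coordinates, $v=\hat u-\theta(\varpi(d_{\Gamma^\varepsilon})/\varepsilon)$ up to $O(\varepsilon^\infty)$. So we may regard $\mathcal G$ as a function of $\hat u$ alone. By (b), it is twice differentiable in $\hat u\in C^j$ for large $j$. Its derivatives are $\prec\varepsilon^{-C}$, with $C$ independent of $N$.

Let $\omega=W-\hat W$. Then
$$d\omega=dW-\delta_0^{-1}\omega\,dt,\qquad \partial_t\hat u=\delta_0^{-1}\omega+\Delta\mu,\qquad\|\omega\|_{C^j}\prec\delta_0^{1/2}.$$
Apply Itô's formula to $\mathcal G(\omega)+\frac12D\mathcal G[\omega](\omega)$. The two terms $\pm\delta_0^{-1}D\mathcal G[\omega](\omega)\,dt$ cancel. What remains is
$$\int\mathcal G(d\hat W)=\int\mathcal G(dW)+\frac12\sum_i\int D\mathcal G[g_i](g_i)\,dt$$
up to an error $\prec\varepsilon^{-C}\delta_0^{1/2}$, which is at most $\varepsilon$ for large $N$. Here and below, stochastic integrals are bounded uniformly in $\phi$ by stopping and Doob's inequality in $H^{-k_0}$.

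Varying $\hat u$ in the direction $g$ moves $\Gamma^\varepsilon$ with normal speed $k=-g/|\nabla\hat u|$. On $\Gamma^\varepsilon$ we have $\varepsilon|\nabla\hat u|=\theta'(0)+\varepsilon\partial_rv$, so Proposition 8 and (4.1) give $\|k\|_{H^m}\prec\varepsilon\|g\|_{C^m}$. The variation of $v$ is $g+k\zeta$, and $\|k\zeta\|\prec\varepsilon^{1/2}\|g\|_{C^m}$. Hence
$$|D\mathcal G[g](g)-\mathcal Q(g,g)|\prec\varepsilon^{1/2}\|g\|_{C^m}^2.$$

Also $\int\mathcal Q(v,dW)\prec\varepsilon^{1/2}$. Finally, extending the $\lambda$-integral to $0$ costs $O(\varepsilon^{1/2})$, so
$$\frac12\sum_i\mathcal Q(g_i,g_i)=\int_\Gamma\Big(\tfrac12\mathfrak a\,\Lambda\phi-\tfrac14\sum_{i,\pm}\psi^\pm B^\pm g_i\,Bg_i\Big)+O(\varepsilon^{1/2}).$$
Substituting in (7.9) gives (1.4). ∎

## 8. Proof of Theorem 2

We may assume $\eta<\nu/2$. Fix an integer $j>\max(j_0,k+d+1)$, and take $m$ large in terms of $j$ and $\eta$.

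On $[\tau_i,\tau_{i+1}]$, up to $\tau_\varepsilon$, let $\xi$ and $\xi^\varepsilon$ be the heights of $\Gamma_t$ and $\Gamma^\varepsilon_t$ in the current chart. By the bootstrap, they are $o(1)$-close in $H^{m+1}$. Let $F$ and $S_l$ be the coefficients of the limit equation. Proposition 9 gives
$$\xi^\varepsilon_t=\xi^\varepsilon_{\tau_i}+\int_{\tau_i}^tF(\xi^\varepsilon)\,ds+\sum_l\int_{\tau_i}^tS_l(\xi^\varepsilon)\,d\beta_l+e_t,\qquad\|e\|_{H^{-k_0}}\prec\varepsilon^\nu .$$
When $\sigma>0$, all terms containing the noise are $\prec\varepsilon^\sigma$, and we have included them in $e$.

The identity itself and Lemma 3 give $\|e\|_{H^{m-3}}\prec1$. For large $m$, interpolation yields $\|e\|_{H^{j+1/2}}\prec\varepsilon^{\nu-\eta/2}$.

Put $\rho=\xi^\varepsilon-e-\xi$. Apply Itô's formula, and use (3.2) along the segment from $\xi$ to $\xi^\varepsilon$:
$$d\|\rho\|^2_{H^{j-1}}\le C\big(\|\rho\|^2_{H^{j-1}}+\|e\|^2_{H^{j+1/2}}\big)dt+d(\text{local martingale}).$$
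The constant is deterministic, since $\xi$ stays in a fixed compact set. Stop when the bound on $e$ or the closeness of $\xi^\varepsilon$ to $\xi$ fails. Gronwall's lemma and the maximal inequality for nonnegative supermartingales then propagate the bound
$$\|\xi^\varepsilon-\xi\|_{H^{j-1}}\prec\varepsilon^{\nu-\eta/2} \tag{8.1}$$
from $\tau_i$ to the whole interval. Changes of chart preserve this bound, and their number is almost surely finite and independent of $\varepsilon$. Hence (8.1) holds up to $\tau_\varepsilon$.

It remains to close the bootstrap. Estimate (8.1) strictly improves (d), and Proposition 8 strictly improves (c). By (7.2) and (4.1),
$$\|v\|_\infty+\varepsilon\|\nabla v\|_\infty\prec\varepsilon^{1/2}. \tag{8.2}$$
Therefore $\|u\|_\infty\le1+o(1)$. The function $\Theta+v$ is bounded away from zero for $|r|\ge\varepsilon$, and $\varepsilon\partial_r(\Theta+v)\ge c>0$ for $|r|\le\varepsilon$. On the zero set, $\varepsilon\hat n\cdot\nabla\hat u=2^{-1/2}+o(1)$. These bounds strictly improve (a) and (b). The same argument shows that (a)–(d) hold at $t=0$.

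By continuity and the implicit function theorem, $\mathbb P(\tau_\varepsilon=\tau)\to1$. Assertions 1 and 2 for $\hat u$ now follow from (8.1) and (8.2). They pass to $u$, because $\|u-\hat u\|_{C^{m}}\prec\varepsilon^{N/2}$ with $N$ as large as we please. ∎
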